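\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,enumitem,geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sse}{\subseteq}
\renewcommand{\epsilon}{\varepsilon}

\title[The Diaconis--Freedman Conjecture]{Parabolic Traces and the Diaconis--Freedman Conjecture on Transient Markov Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

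\begin{document}

\begin{abstract}
We prove the 1980 conjecture of Diaconis and Freedman that the partially exchangeable $\sigma$-field of a transient Markov chain is generated by its total transition counts. The result holds for every transient partially exchangeable process. The proof treats the trace of the process as a directed graph and identifies its Green's function by means of a barrier at infinity. We also determine all extreme transient partially exchangeable laws: they correspond bijectively to the infinite Eulerian graphs which are parabolic and whose wired spanning forest is one-ended. Here parabolicity has an Ahlfors-type and a Khas'minski\u{\i}-type characterization. As an application, we answer Kaimanovich's question on occupation numbers for chains without alternating cycles.
\\[3mm]
2020 {\em Mathematics Subject Classification.} Primary 60G09, 60J10; Secondary 31C20, 05C45.
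\end{abstract}

\maketitle

\section{Introduction}

Let $Z=(Z_n)_{n\geq0}$ be a Markov chain on a countable set which visits every state only finitely often. Write $M_n(x,y)$ for the number of jumps from $x$ to $y$ among the first $n$ steps, and $M=\lim_nM_n$ for the total transition counts. An event is partially exchangeable if it is unaffected by those rearrangements of a finite initial part of the trajectory which preserve the starting point and the transition counts. These events form the $\sigma$-field
\[
\cP=\bigcap_{n}\cP_n,\qquad \cP_n=\sigma(Z_0,M_n,Z_n,Z_{n+1},\ldots).
\]

Diaconis and Freedman \cite{DF80} extended de Finetti's theorem by showing that a recurrent process whose law is invariant under such rearrangements is a mixture of Markov chains. For the transient case they made a conjecture which, in the formulation of \cite{JLP08}, reads
\[
\cP=\sigma(M)\qquad\text{up to null sets.}
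\]
Since $\cP_n=\sigma(M)\vee\sigma(Z_n,Z_{n+1},\ldots)$, the problem is to show that the remote future says nothing more about the first steps once $M$ is known. Kaimanovich \cite{K91} asked the analogous question for exchangeable events and occupation numbers.

Earlier work relies mostly on cutpoints of the trajectory. James and Peres \cite{JP97} showed that the conjecture holds when there are infinitely many of them, and verified this for large classes of random walks on groups, see also \cite{B03}. The most general result known to us is due to Halberstam and Hutchcroft \cite{HH23}. It covers, in particular, chains whose Green's function decays polynomially along the trajectory. Cutpoints cannot settle the general case. James, Lyons and Peres \cite{JLP08} found a transient birth-and-death chain with only finitely many of them, and Benjamini, Gurel-Gurevich and Schramm \cite{BGS11} found a simple random walk of bounded degree with the same property. Nearest neighbor walks on trees are treated separately in \cite{JLP08}.

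We prove the conjecture for all transient chains, and indeed for all transient partially exchangeable processes (Theorem~\ref{thm:DF}). The proof gives a formula for the law of the process given $M$, and hence a de Finetti theorem for the transient case (Corollary~\ref{cor:deFinetti}). We then characterize the matrices which index the extreme laws (Theorem~\ref{thm:class}).

The approach has a parallel in the study of parabolicity by Adriani, Fischer and Setti \cite{AFS25}. There the Green's function is constructed along an exhaustion, and a contribution from infinity is excluded by applying the comparison principle on finite sets to a barrier. We use a similar scheme on the \emph{trace} of the process, the directed graph with $M(x,y)$ edges from $x$ to $y$. Given $\cP_n$, the law of the first step can be expressed by the Green's function of the finite graph $M_n$. In the limit, the remote future can therefore act only through a harmonic function on the trace. Our main observation is that this Green's function is bounded at $x$ by the conditional probability of returning to the starting point after a visit to $x$. That bound is a barrier vanishing at infinity, and it forces the harmonic function to be zero.

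The results of \cite{AFS25} concern symmetric weights, so we prove the directed statements that we need. The counting goes back to the BEST theorem \cite{AB51}, which was applied to Markov chains by Whittle \cite{W55} and to partial exchangeability by Zaman \cite{Z84}.

Section~\ref{sec:setting} fixes the notation and collects the combinatorial tools. In Section~\ref{s:barrier} we construct the barrier, and in Section~\ref{s:DF} we prove the conjecture. Section~\ref{s:para} characterizes parabolicity, and Section~\ref{s:forest} classifies the extreme laws. Section~\ref{sec:appl} contains examples and a partial answer to Kaimanovich's question, which we do not settle in general. The comparison principle is proved in the appendix.

\section{Setting the Scene}\label{sec:setting}

\subsection{Partially Exchangeable Laws}
Let $I$ be a countably infinite set, let $Z$ be the coordinate process on $I^{\NN_0}$, and let $\cF_k=\sigma(Z_0,\ldots,Z_k)$. For a word $w=(x_0,\ldots,x_n)$ we put
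\[
[w]=\{Z_0=x_0,\ldots,Z_n=x_n\},\qquad M_w(x,y)=\#\{i<n:(x_i,x_{i+1})=(x,y)\}.
\]
A law $\PP$ on $I^{\NN_0}$ is \emph{partially exchangeable} if $\PP[w]$ depends only on $x_0$ and $M_w$. It is \emph{transient} if almost surely every state is visited finitely often. Markov chains and their mixtures are partially exchangeable.

The $\sigma$-fields $\cP_n$ decrease, and $M$ is $\cP$-measurable. The last letter of $w$ is determined by $x_0$ and $M_w$. Hence a partially exchangeable law has the following property.
\begin{enumerate}[label=(U)]
\item\label{U} Given $\cP_n$, the word $(Z_0,\ldots,Z_n)$ is uniformly distributed among the words with first letter $Z_0$ and counts $M_n$.
\end{enumerate}

\subsection{Directed Graphs and Green's Functions}
A \emph{graph} is a countable set $X$ with a function $b\colon X\times X\to\NN_0$ such that $d(x):=\sum_yb(x,y)<\infty$ for all $x$. We think of $b(x,y)$ distinguishable edges with tail $x$ and head $y$. Loops are allowed, and all paths are directed. The Laplacian and the reversed Laplacian are
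\[
\Delta f(x)=\sum_yb(x,y)\bigl(f(x)-f(y)\bigr),\qquad
\Delta^*f(x)=\sum_yb(y,x)\bigl(f(x)-f(y)\bigr).
\]
We call $f$ \emph{harmonic} on a set if $\Delta f=0$ there. For finite $W\sse X$, let
\[
L_W=\bigl(d(x)\one_{\{x=y\}}-b(x,y)\bigr)_{x,y\in W}.
\]

A finite set $W$ is \emph{drained} if from each of its vertices some path leaves $W$. Subsets of drained sets are drained. For such $W$, the comparison principle, Lemma~\ref{lem:comp}, shows that $L_W$ is invertible. Its inverse $g_W$, extended by zero to $X\times X$, is the \emph{Green's function} of $W$, so that
\[
\Delta g_W(\cdot,z)=\one_z\quad\text{on }W,\qquad z\in W.
\]
By the same lemma, $g_W$ is non-negative and increases with $W$. The equation at $z$ gives $g_W(z,z)\geq1/d(z)$.

A list $s=(s_1,\ldots,s_k)$ of vertices, which may lie outside $W$, \emph{balances} $W$ if
\[
d(x)=\sum_{y\in W}b(y,x)+\#\{i:s_i=x\},\qquad x\in W.
\]
This says that column $x$ of $L_W$ has sum $\#\{i:s_i=x\}$. For drained $W$ it follows that
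\begin{equation}\label{eq:sum}
\sum_{i}g_W(s_i,z)=1,\qquad z\in W.
\end{equation}

\begin{definition}
An infinite graph is \emph{Eulerian with source $o\in X$} if every vertex can be reached from $o$ and
\[
d(x)=\sum_yb(y,x)+\one_o(x),\qquad x\in X.
\]
\end{definition}

Both $X=\{d>0\}$ and $o$ are determined by $b$, so we denote the graph by $b$. The trace $M$ of a transient trajectory is Eulerian, with source $Z_0$ and with the visited states as vertices.

Let $b$ be Eulerian. The number of edges leaving a finite set exceeds the number of edges entering it by one if the set contains $o$, and the two numbers agree otherwise. Since every vertex can be reached from $o$, some edge leaves each non-empty finite set. Consequently all finite sets are drained.

Let $(W_j)$ be an increasing exhaustion of $X$ by finite sets containing $o$, and write $g_j=g_{W_j}$. The \emph{canonical list} of $W_j$ consists of $s_1=o$ and the heads of the edges entering $W_j$ from outside. It balances $W_j$, so $g_j(o,z)\leq1$ by \eqref{eq:sum}. Moreover, $\Delta g_j(\cdot,z)\geq0$ on $W_j$ gives $g_j(y,z)\leq d(x)g_j(x,z)$ whenever $x\in W_j$ and $b(x,y)>0$. Hence the \emph{Green's function}
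\[
g(x,z):=\lim_{j\to\infty}g_j(x,z)
\]
is finite. It does not depend on the exhaustion, and $\Delta g(\cdot,z)=\one_z$ on $X$.

\begin{lemma}\label{lem:inf}
Let $b$ be Eulerian and let $R$ be the set of vertices which can be reached from $z$. Then $\inf_Rg(\cdot,z)=0$.
\end{lemma}
\begin{proof}
Let $m$ be the infimum. No edge leaves $R$, so comparison on $W_j\cap R$ gives $g_j(\cdot,z)\leq g(\cdot,z)-m$ on $R$ for large $j$. Letting $j\to\infty$ yields $m=0$.
\end{proof}

\subsection{Forests and Decompositions}
Let $W$ be a finite set in an arbitrary graph, with $d\geq1$ on $W$. A \emph{forest of $W$} is a choice of one edge out of each vertex of $W$ such that the chosen edges contain no cycle. The \emph{root} $\rho(x)$ is the first vertex outside $W$ which is reached from $x$ along chosen edges. The \emph{past} of $z\in W$ is the set of vertices from which chosen edges lead to $z$, including $z$ itself.

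We use two classical facts, see \cite[Chapter~4]{LP16} and \cite{W96}. By the directed matrix-tree theorem, the number of forests of $W$ is $\det L_W$. If $W$ is drained, then, by Wilson's theorem, the root of $x$ in a uniform forest has the law of the exit point from $W$ of the Markov chain with transition probabilities $b(x,y)/d(x)$ started at $x$. In particular,
\begin{equation}\label{eq:wilson}
E\bigl[f(\rho(x))\bigr]=f(x)\qquad\text{if $f$ is harmonic on $W$.}
\end{equation}

Suppose that $s$ balances $W$. A \emph{decomposition of $W$} is a tuple of paths $(\gamma_1,\ldots,\gamma_k)$ which together use every edge with tail in $W$ exactly once, where $\gamma_i$ starts at $s_i$ and stops at its first vertex outside $W$. If $s_i\notin W$, then $\gamma_i$ is trivial.

Part (a) of the next lemma is a form of the BEST theorem. Part (c) is related to the unbiasedness of maximum likelihood value estimators studied in \cite{GO11}.

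\begin{lemma}\label{lem:BEST}
Let $s$ balance $W$. In \textup{(b)} and \textup{(c)}, assume that $W$ is drained and choose a decomposition uniformly.
\begin{enumerate}[label=(\alph*)]
\item The number of decompositions is $\det L_W\prod_{x\in W}(d(x)-1)!$.
\item Traverse the paths one after another, in any fixed order. Then the last edges used out of the vertices of $W$ form a uniform forest. Every vertex of the path traversed last has the endpoint of that path as its root.
\item If $f$ is harmonic on $W$, then the mean of $f$ at the endpoint of $\gamma_i$ is $f(s_i)$, for every $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix the order of traversal. A decomposition then orders the edges out of each vertex of $W$, and it is determined by these orderings. The last edges contain no cycle, since the time of last departure strictly increases along them.

Conversely, take orderings whose last edges form a forest. Start the paths in turn, always using the first unused edge. By balance, no path gets stuck in $W$. At the end, each $x\in W$ is the tail of as many unused edges as it is the head of unused edges with tail in $W$. Summing over $x$ shows that no unused edge leaves $W$. Suppose that some edge out of $x\in W$ is unused. Then the last edge out of $x$ is unused, and so is some edge out of its head. Continuing along the forest, we find an unused edge which leaves $W$, a contradiction.

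Thus each forest arises from exactly $\prod_{x\in W}(d(x)-1)!$ decompositions. This proves (a) and the first claim in (b). If $x\in W$ lies on the path traversed last, then the last edge out of $x$ belongs to that path, which gives the second claim. For (c), traverse $\gamma_i$ last and apply (b) and \eqref{eq:wilson}.
\end{proof}

\begin{lemma}[First step]\label{lem:first}
Let $W$ be drained and balanced by $s$, with $s_1=z\in W$. In a uniform decomposition, $\gamma_1$ begins with a given edge from $z$ to $y$ with probability $1$ if $d(z)=1$, and with probability
\[
\frac{1-g_W(z,z)+g_W(y,z)}{d(z)-1}
\]
otherwise. Given the first edge, the rest is a uniform decomposition in the graph without that edge, with $s_1$ replaced by $y$, and with $z$ removed from $W$ if $d(z)=1$.
\end{lemma}
\begin{proof}
If $d(z)=1$, then by balance no edge with tail in $W$ enters $z$ and no other path starts at $z$. This case and the last statement are therefore clear. If $d(z)\geq2$, deleting the edge subtracts $(\one_z-\one_y)|_W$ from row $z$ of $L_W$. This rank one change multiplies the determinant by $1-g_W(z,z)+g_W(y,z)$. Now apply Lemma~\ref{lem:BEST}(a).
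\end{proof}

Let $U\sse W$. If we delete the edges with tail in $U$ from a decomposition of $W$, the paths fall into \emph{pieces}, possibly trivial ones. There is one piece starting at each $s_i$ and one following each deleted edge. The pieces form a decomposition $D$ of $W\setminus U$ for this longer list. Given any such $D$, redirect each edge with tail in $U$ to the endpoint of the piece following it, and let $L^D$ be the matrix $L_U$ of the resulting graph. We write $Q$ for the uniform law on the decompositions $D$, and also for the corresponding expectation.

\begin{lemma}[Cutting]\label{lem:cut}
Let $W$ be drained and balanced by $s$. The pieces of a uniform decomposition of $W$ have density $\det L^D/Q[\det L^D]$ with respect to $Q$.
\end{lemma}
\begin{proof}
Exactly $d(x)$ pieces end at each $x\in U$. Hence, in the redirected graph, $U$ is balanced by the endpoints of the pieces starting at $s_1,\ldots,s_k$. The ways of assembling $D$ into a decomposition of $W$ are precisely the decompositions of $U$ in that graph. By Lemma~\ref{lem:BEST}(a), there are $\det L^D\prod_{x\in U}(d(x)-1)!$ of them.
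\end{proof}

\section{Transient Partially Exchangeable Laws}

\subsection{A Barrier at Infinity}\label{s:barrier}
Let $w=(x_0,\ldots,x_n)$ be a word with $x_0=o$, and let $W$ be its set of letters. Add to the graph $M_w$ one edge from $x_n$ to a new vertex $\dagger$. Then $W$ is drained and balanced by the one-term list $(o)$. The decompositions of $W$ correspond to the words with first letter $o$ and counts $M_w$, each word being represented $\prod_{x,y}M_w(x,y)!$ times. We set
\[
u_w=g_W(\cdot,o),
\]
extended by zero outside $W$. By \eqref{eq:sum}, $u_w(o)=1$. The following inequality is the key step.

\begin{proposition}\label{prop:barrier}
Choose a word uniformly among those with first letter $o$ and counts $M_w$. For every $x\in W\setminus\{o\}$,
\[
u_w(x)\leq P(\text{the word visits $o$ after some visit to $x$}).
\]
\end{proposition}
\begin{proof}
We cut at $U=\{o,x\}$. Let $\alpha$ be the number of edges out of $o$ whose piece ends at $x$, and let $\beta$ be the number of edges out of $x$ whose piece ends at $o$. The event in the statement is $\{\beta\geq1\}$. The columns of $L^D$ have sums $1$ and $0$, so
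\[
L^D=\begin{pmatrix}\beta+1&-\alpha\\-\beta&\alpha\end{pmatrix},\qquad\det L^D=\alpha.
\]
Of the pieces which follow the edges out of $x$, exactly $d(x)-\alpha$ end at $x$ and $\beta$ end at $o$. The remaining $\alpha-\beta$ end at $\dagger$. In particular $\alpha\geq\beta$, and Lemma~\ref{lem:cut} gives
\[
P(\beta\geq1)=\frac{Q[\alpha\one_{\{\beta\geq1\}}]}{Q[\alpha]}\geq\frac{Q[\beta]}{Q[\alpha]}.
\]
The function $u_w$ is harmonic on $W\setminus\{o\}$, with $u_w(o)=1$ and $u_w(\dagger)=0$. Using harmonicity at $x$, and then Lemma~\ref{lem:BEST}(c) on $W\setminus U$, we obtain
\[
d(x)u_w(x)=\sum_yb(x,y)u_w(y)=Q\bigl[(d(x)-\alpha)u_w(x)+\beta\bigr].
\]
Thus $u_w(x)=Q[\beta]/Q[\alpha]$, which completes the proof.
\end{proof}

\begin{proposition}\label{prop:conv}
Let $\PP$ be transient and partially exchangeable with $Z_0=o$. Let $u_n=u_{(Z_0,\ldots,Z_n)}$, and let $g$ be the Green's function of the trace $M$. Then almost surely $u_n\to g(\cdot,o)$ pointwise on the trace. In particular, $g(o,o)=1$.
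\end{proposition}
\begin{proof}
Let $(I_j)$ be an increasing exhaustion of $I$ by finite sets containing $o$. Let $A_j$ be the event that $Z$ visits $o$ after having left $I_j$. By transience, these events decrease to a null set. Put $\epsilon_{j,n}=\PP(A_j\mid\cP_n)$. By backward martingale convergence and monotone convergence,
\begin{equation}\label{eq:eps}
\lim_{j\to\infty}\lim_{n\to\infty}\epsilon_{j,n}=\lim_{j\to\infty}\PP(A_j\mid\cP)=0\qquad\text{almost surely.}
\end{equation}
Property \ref{U}, Proposition~\ref{prop:barrier} and the fact that $u_n$ vanishes at unvisited states give
\[
0\leq u_n(x)\leq\epsilon_{j,n}\qquad\text{for all }x\in I\setminus I_j.
\]

Let $X$ be the set of visited states and $W_j=I_j\cap X$. Suppose that $n$ exceeds the time of the last visit to $I_j$. Then the finite graph defining $u_n$ has the same edges out of $W_j$ as the trace. So $u_n-g_j(\cdot,o)$ is harmonic on $W_j$ with respect to the trace, and it takes values in $[0,\epsilon_{j,n}]$ on $X\setminus W_j$. The comparison principle yields
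\[
g_j(\cdot,o)\leq u_n\leq g_j(\cdot,o)+\epsilon_{j,n}\qquad\text{on }X.
\]
Let $n\to\infty$ and then $j\to\infty$, and use \eqref{eq:eps}.
\end{proof}

\subsection{The Conjecture and a de Finetti Theorem}\label{s:DF}
For an Eulerian graph $b$ with source $o$ and Green's function $g$, we define
\[
p(b;y)=\begin{cases}
b(o,y)&\text{if }d(o)=1,\\[1mm]
\dfrac{b(o,y)\,g(y,o)}{d(o)-1}&\text{if }d(o)\geq2.
\end{cases}
\]
We set $p(b;y)=0$ if $y$ is not a vertex of $b$ or if the matrix $b$ is not an Eulerian graph. This is a measurable function of $b$.

\begin{theorem}[Diaconis--Freedman conjecture]\label{thm:DF}
Let $\PP$ be transient and partially exchangeable. Then, for all $k\geq0$ and $y\in I$,
\begin{equation}\label{eq:rule}
\PP(Z_{k+1}=y\mid\cP\vee\cF_k)=p(M-M_k;y)\qquad\text{almost surely.}
\end{equation}
Moreover, $\cP=\sigma(M)$ up to null sets.
\end{theorem}
\begin{proof}
Fix a word $w=(x_0,\ldots,x_k)$ with $\PP[w]>0$. Conditioned on $[w]$, the shifted process $(Z_{k+n})_{n\geq0}$ is transient and partially exchangeable, starts at $x_k$, and has trace $M-M_w$. On $[w]$, its $\sigma$-field $\cP_n$ coincides with $\cP_{k+n}\vee\cF_k$. Applying \ref{U}, Lemma~\ref{lem:first} and Proposition~\ref{prop:conv} to the shifted process, we obtain
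\[
\lim_{n\to\infty}\PP(Z_{k+1}=y\mid\cP_{k+n}\vee\cF_k)=p(M-M_k;y)
\]
almost surely on $[w]$, and hence almost surely. The limit is measurable with respect to $\cP\vee\cF_k$, which is contained in every $\cP_{k+n}\vee\cF_k$. Conditioning on it and using bounded convergence gives \eqref{eq:rule}.

Since $Z_0$ and $M$ are $\cP$-measurable, induction on $k$ now shows that
\begin{equation}\label{eq:product}
\PP([w]\mid\cP)=\one_{\{Z_0=x_0\}}\prod_{i=0}^{k-1}p\bigl(M-M_{(x_0,\ldots,x_i)};x_{i+1}\bigr)
\end{equation}
for every word $w=(x_0,\ldots,x_k)$. The right-hand side is a function of $M$, because $Z_0$ is the source of $M$. By the monotone class theorem, $\PP(A\mid\cP)$ has a $\sigma(M)$-measurable version for every event $A$. Taking $A\in\cP$ proves the last claim.
\end{proof}

We call an Eulerian graph $b$ with vertices in $I$ \emph{realizable} if $M=b$ almost surely under some partially exchangeable law.

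\begin{corollary}[de Finetti theorem for transient processes]\label{cor:deFinetti}
A realizable graph $b$ is realized by exactly one partially exchangeable law $\PP_b$. Every transient partially exchangeable law has a unique representation
\[
\PP=\int\PP_b\,\nu(\mathrm db),
\]
and $\nu$ is the law of $M$. The laws $\PP_b$ are precisely the extreme transient partially exchangeable laws.
\end{corollary}
\begin{proof}
Uniqueness of $\PP_b$ follows from \eqref{eq:product}. If two words have the same first letter and the same counts, then by \ref{U} their cylinders have the same conditional probability given $M$. So almost every conditional law of $Z$ given $M=b$ is partially exchangeable, and it equals $\PP_b$. In any representation, $\nu$ must be the law of $M$.

If $\PP_b$ is a proper mixture of two partially exchangeable laws, then both realize $b$, so both equal $\PP_b$. If $M$ is not almost surely constant, then splitting $\nu$ shows that $\PP$ is not extreme.
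\end{proof}

\subsection{Ahlfors- and Khas'minski\u{\i}-type Characterizations}\label{s:para}
It remains to decide which graphs are realizable. The first of two conditions is the following.

\begin{definition}
An Eulerian graph is \emph{parabolic} if $g(o,z)=1$ for all $z\in X$.
\end{definition}

The chain with transition probabilities $b(x,y)/d(x)$ started at $o$ jumps from $x$ to $y$ on average $g(o,x)b(x,y)$ times. So parabolicity means that this chain reproduces $b$ in expectation. The name refers to the reversed Laplacian, as the next result shows. It is a directed, linear counterpart of \cite[Sections~3.6, 3.9 and 3.10]{AFS25}. The summation argument is classical, see \cite{MSZ78,V12}.

\begin{proposition}\label{prop:para}
For an Eulerian graph, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item The graph is parabolic.
\item There is $\kappa\geq0$ with finite sublevel sets such that $\Delta^*\kappa\geq0$ on $X\setminus\{o\}$.
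\item Every bounded $f$ with $\Delta^*f\leq0$ on $X\setminus\{o\}$ satisfies $f\leq f(o)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $v_j=1-g_j(o,\cdot)$. Then $0\leq v_j\leq1$, and $v_j=1$ outside $W_j$. Row $o$ of the identity $g_jL_{W_j}=\mathrm{Id}$ reads
\begin{equation}\label{eq:dual}
\Delta^*v_j+\one_ov_j=0\qquad\text{on }W_j.
\end{equation}
Outside $W_j$ the function $v_j$ is maximal. Hence $\Delta^*v_j\geq0$ on $X\setminus\{o\}$.

(i) $\implies$ (ii): Since $v_j\to0$ pointwise, there is a subsequence with $v_{j_m}\leq2^{-m}$ on $W_m$. Take $\kappa=\sum_mv_{j_m}$.

(ii) $\implies$ (iii): For $\epsilon>0$, the function $f-\epsilon\kappa$ attains its maximum. If it does so at $x\neq o$, then it also does so at the tail of every edge into $x$. Following a path from $o$ to $x$ backwards, we see that the maximum is attained at $o$. Now let $\epsilon\to0$.

(iii) $\implies$ (i): The function $v=1-g(o,\cdot)\geq0$ satisfies \eqref{eq:dual} on $X$. By (iii), $v\leq v(o)$, so $\Delta^*v(o)\geq0$. The equation at $o$ then gives $v(o)\leq0$, and thus $v=0$.
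\end{proof}

\subsection{The Spanning Forest Perspective}\label{s:forest}

\begin{definition}
An Eulerian graph has a \emph{one-ended wired forest} if for all $z\in X$ and $\epsilon>0$ there is a finite set $B$ such that
\[
\limsup_{j\to\infty}P(\text{the past of $z$ in a uniform forest of $W_j$ is not contained in $B$})\leq\epsilon.
\]
\end{definition}

In other words, all pasts stay finite in the infinite volume limit. The next theorem holds for every choice of the exhaustion. The device of turning $z$ into an additional root is borrowed from the study of ends of spanning forests by Lyons, Morris and Schramm \cite{LMS08}.

\begin{theorem}[Characterization of the extreme laws]\label{thm:class}
For an Eulerian graph $b$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item The graph is realizable.
\item The graph is parabolic and has a one-ended wired forest.
\end{enumerate}
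In this case, $\PP_b$ is the limit in law of the path $\gamma_1$ in a uniform decomposition of $W_j$ with its canonical list.
\end{theorem}
\begin{proof}
Let $P_j$ be the law of this uniform decomposition and $E_j$ its expectation. Fix $z\in X$ and take $j$ so large that $z\in W_j$. We cut at $U=\{z\}$ and write $Q_j$ for the law $Q$ of Lemma~\ref{lem:cut}.

Here $\det L^D$ equals the number $K$ of indices $i$ for which the piece starting at $s_i$ ends at $z$. Under $P_j$, this is the number of paths which visit $z$. The function
\[
h_j=g_j(\cdot,z)/g_j(z,z)
\]
is harmonic on $W_j\setminus\{z\}$ and equals $\one_z$ elsewhere. By Lemma~\ref{lem:BEST}(c), the piece starting at $s_i$ ends at $z$ with $Q_j$-probability $h_j(s_i)$. By \eqref{eq:sum}, $Q_j[K]=1/g_j(z,z)$. Hence the density in Lemma~\ref{lem:cut} is
\begin{equation}\label{eq:density}
g_j(z,z)K\leq g(z,z)d(z),
\end{equation}
and
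\[
g_j(o,z)=E_j\bigl[K^{-1}\one_{\{\gamma_1\text{ visits }z\}}\bigr].
\]
Let $C_z$ be the event that $\gamma_1$ is the only path which visits $z$. It follows that
\begin{equation}\label{eq:C}
P_j(C_z)\leq g_j(o,z)\leq\tfrac12\bigl(1+P_j(C_z)\bigr).
\end{equation}

\smallskip
(i) $\implies$ (ii): We first show by induction on the length of $w$ that
\[
P_j(\gamma_1\text{ begins with }w)\to\PP_b[w]\qquad\text{whenever }\PP_b[w]>0.
\]
Let $x$ be the last letter of such a word. The graph $b'=b-M_w$ is Eulerian with source $x$, and it is realized by the shifted process conditioned on $[w]$. Let $X'$ be its vertex set and $g'$ its Green's function. By Proposition~\ref{prop:conv}, $g'(x,x)=1$. Given that $\gamma_1$ begins with $w$, the rest is a uniform decomposition of $W_j\cap X'$ in $b'$. By Lemma~\ref{lem:first}, the probability that the next letter is $y$ tends to $p(b';y)$. In view of \eqref{eq:rule}, this completes the induction. The limiting probabilities of the words of a given length sum to one. So, for every $n$, the law of the first $n$ steps of $\gamma_1$ converges in total variation to that under $\PP_b$.

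Under $\PP_b$, all edges out of $z$ are used in finite time. Hence $P_j(C_z)\to1$, and \eqref{eq:C} shows that $b$ is parabolic.

Next, choose at each vertex the last edge used by the trajectory under $\PP_b$. Every vertex in the past of $z$ is visited no later than the last visit to $z$, so this past is finite. Take a finite set $B\ni z$ which contains it with probability at least $1-\epsilon$. Let $B'$ be the finite set consisting of $B$ and the tails of all edges into $B$. Whether the past of $z$ lies in $B$ depends only on the edges chosen at the vertices of $B'$. Take $n$ such that, with probability at least $1-\epsilon$, all edges out of $B'$ are used in the first $n$ steps. On this event those steps determine the last edges out of $B'$, and the same is true for $\gamma_1$. By Lemma~\ref{lem:BEST}(b), the upper limit in the definition of a one-ended wired forest is at most $2\epsilon$.

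\smallskip
(ii) $\implies$ (i): In a uniform forest of $W_j\setminus\{z\}$, let $T_j$ be the set of vertices with root $z$, including $z$. We claim that
\begin{equation}\label{eq:tight}
\inf_{B\text{ finite}}\ \limsup_{j\to\infty}P(T_j\not\sse B)=0.
\end{equation}
Let $0<\epsilon<1$. By Lemma~\ref{lem:inf}, there is a self-avoiding path $z=z_0,z_1,\ldots,z_l$ with $d(z)g(z_l,z)<\epsilon$. Let $j$ be so large that it lies in $W_j$. By \eqref{eq:wilson},
\[
P(z_l\in T_j)=h_j(z_l)<\epsilon.
\]

If $z_l\notin T_j$, let $i$ be minimal with $z_{i+1}\notin T_j$, and modify the forest by choosing the edges of the path at $z_0,\ldots,z_i$. The vertices outside $T_j$ keep their routes out of $W_j$. The vertices in $T_j$ are now led to $z_i$ and then to $z_{i+1}$. So we obtain a forest of $W_j$ in which the past of $z_i$ contains $T_j$. For given $i$, this map is at most $\prod_{m=1}^ld(z_m)$-to-one. By Cramer's rule,
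\[
\det L_{W_j}/\det L_{W_j\setminus\{z\}}=1/g_j(z,z)\leq d(z).
\]
Therefore
\[
P(T_j\not\sse B)\leq\epsilon+\prod_{m=0}^ld(z_m)\sum_{i<l}P(\text{the past of $z_i$ is not contained in $B$}),
\]
where the pasts refer to a uniform forest of $W_j$. Since the wired forest is one-ended, \eqref{eq:tight} follows.

Any given piece may be traversed last. By Lemma~\ref{lem:BEST}(b), the $Q_j$-probability that it ends at $z$ and is not contained in $B$ is thus at most $P(T_j\not\sse B)$. On $C_z$, every vertex of $\gamma_1$ up to its last visit to $z$ lies on a piece which ends at $z$. This piece starts at $s_1$ or follows one of the $d(z)$ edges out of $z$. By \eqref{eq:density}, the $P_j$-probability that $C_z$ occurs and this part of $\gamma_1$ is not contained in $B$ is at most
\[
(d(z)+1)\,d(z)\,g(z,z)\,P(T_j\not\sse B).
\]
Parabolicity and \eqref{eq:C} give $P_j(C_z)\to1$, and $\gamma_1$ makes at most $\sum_{x\in B}d(x)$ steps from vertices of $B$. Together with \eqref{eq:tight}, this shows that
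\begin{equation}\label{eq:complete}
\lim_{n\to\infty}\liminf_{j\to\infty}P_j(\text{the first $n$ steps of $\gamma_1$ use all edges out of $z$})=1.
\end{equation}

There are only finitely many paths of a given length starting at $o$, and they lie in $W_j$ for large $j$. Along a subsequence, $\gamma_1$ therefore converges in law to an infinite path. Its counts are at most $b$, and they equal $b$ by \eqref{eq:complete}, since $z$ was arbitrary. For large $j$, the number of decompositions in which $\gamma_1$ begins with a word $w$ starting at $o$ depends only on $M_w$. Hence the limit is partially exchangeable, and it realizes $b$.
\end{proof}

\section{Applications}\label{sec:appl}

Corollary~\ref{cor:deFinetti} and Theorem~\ref{thm:class} show that the trace of every transient Markov chain is almost surely parabolic. This may be compared with the theorem of Benjamini, Gurel-Gurevich and Lyons \cite{BGL07} that the undirected trace of a random walk on a network is recurrent.

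The first two examples show that neither condition in Theorem~\ref{thm:class} can be dropped.

\begin{example}[An area criterion]
Let $X=\NN_0$, and for integers $N_k\geq2$ let
\[
b(k,k+1)=N_k,\qquad b(k+1,k)=N_k-1.
\]
This graph is Eulerian with source $0$. The increasing function
\[
f(k)=\prod_{i<k}\frac{N_i}{N_i-1}
\]
satisfies $\Delta^*f=0$ on $X\setminus\{0\}$. By Proposition~\ref{prop:para}, the graph is parabolic if and only if $f$ is unbounded.

The wired forest is always one-ended. Indeed, if $x>z$ and the past of $z$ is not contained in $\{0,\ldots,x-1\}$, then it contains $x$. Deleting the edge chosen at $z$, and using \eqref{eq:wilson} and Cramer's rule, we see that this has probability at most $d(z)g(x,z)$. As $g>0$, Lemma~\ref{lem:inf} shows that this bound is arbitrarily small for suitable large $x$. Hence
\[
b\text{ is realizable}\quad\iff\quad\sum_{k}\frac1{N_k}=\infty,
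\]
in analogy with the area criterion for model graphs in \cite[Section~3.8]{AFS25}.
\end{example}

\begin{example}
Let $X=\ZZ$, with $b(k,k+1)=1$ for all $k$ and $b(k,k-1)=1$ for $k\leq0$. This graph is Eulerian with source $0$, and $\kappa(k)=|k|$ shows that it is parabolic. It is not realizable, since a path which has used the edge from $0$ to $1$ cannot return to the negative half-line.
\end{example}

We finish with Kaimanovich's question. Let $V_n(x)$ be the number of visits to $x$ up to time $n$, and let $V=\lim_nV_n$. The question is when $V$ generates the exchangeable $\sigma$-field
\[
\mathcal E=\bigcap_n\sigma(V_n,Z_{n+1},Z_{n+2},\ldots).
\]
For a transition matrix $q$, let $H$ be the undirected bipartite graph on two copies of $I$ in which $x^+$ is joined to $y^-$ whenever $q(x,y)>0$. We say that $q$ has \emph{no alternating cycles} if $H$ has no cycles. This includes nearest neighbor walks on trees, for which the next result is due to \cite{JLP08}. It also includes, for instance, all chains on $\ZZ$ with jumps $+2$ and $-1$ and arbitrary site-dependent probabilities. The proof uses a null sequence, which is obtained by convexity as in \cite[Section~3.2]{AFS25}.

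\begin{proposition}
For a transient Markov chain with a fixed starting point $o$ and no alternating cycles, $\mathcal E=\sigma(V)$ up to null sets.
\end{proposition}
\begin{proof}
We have $\sigma(V)\sse\mathcal E\sse\cP$. By Theorem~\ref{thm:DF}, it suffices to show that $M$ is almost surely a function of $V$. For bounded $f$, put
\[
\xi_n(f)=f(Z_{n+1})-qf(Z_n),\qquad \mathcal D(f)=\EE\sum_{n\geq0}\xi_n(f)^2.
\]

Let $(I_j)$ be an increasing exhaustion of $I$ by finite sets, and let $h_j(x)$ be the probability that the chain started at $x$ visits $I_j$ at some time $n\geq0$. Then $qh_j\leq h_j$, and by transience the supermartingale $h_j(Z_n)$ tends to $0$ almost surely. Summing the inequality
\[
q(h_j^2)-(qh_j)^2\leq\bigl(q(h_j^2)-h_j^2\bigr)+2(h_j-qh_j)
\]
along the chain and taking expectations gives $\mathcal D(h_j)\leq2h_j(o)-h_j(o)^2\leq1$. As $\mathcal D$ is a sum of expected conditional variances, $f_j=(2h_j-1)_+$ satisfies $\mathcal D(f_j)\leq4$.

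Since $f_j\to1$ pointwise, $(\xi_n(f_j))_n$ tends to zero pointwise, and hence weakly in $L^2(\PP;\ell^2)$. By Mazur's lemma there are finite convex combinations $e_m$ of $\{f_j:j\geq m\}$ with $\mathcal D(e_m)\to0$. We have $e_m=1$ on $I_m$, and almost surely $e_m(Z_n)=0$ for large $n$. By the conditional Borel--Cantelli lemma, $\sum_nqe_m(Z_n)<\infty$ almost surely.

Let $q(a,c)>0$ and delete the edge $a^+c^-$ from $H$. The component of $a^+$ then has the form $A^+\cup B^-$ with $A,B\sse I$ and $c\notin B$. Thus
\[
\one_{\{(x,y)=(a,c)\}}=\one_A(x)-\one_B(y)\qquad\text{whenever }q(x,y)>0.
\]
Multiply by $e_m(y)$ and sum along the trajectory. For $c\in I_m$ this gives
\[
M(a,c)=\sum_{x\in A}V(x)\,qe_m(x)-\sum_{y\in B}\bigl(V(y)-\one_o(y)\bigr)e_m(y)+\sum_{n\geq0}\one_A(Z_n)\xi_n(e_m).
\]
The first two sums converge absolutely and are functions of $V$. The third is a sum of martingale differences, with second moment at most $\mathcal D(e_m)$. So $M(a,c)$ is a limit in probability of functions of $V$.
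\end{proof}

\appendix
\section{The Comparison Principle}

The following is the directed, linear form of \cite[Appendix~A]{AFS25}.

\begin{lemma}\label{lem:comp}
Let $W$ be drained. If $\Delta u\leq\Delta v$ on $W$, and $u\leq v$ at the heads of all edges leaving $W$, then $u\leq v$ on $W$.
\end{lemma}
\begin{proof}
Suppose that $f=u-v$ has a positive maximum on $W$, attained at $x$. Then $f(x)\geq f(y)$ for the head $y$ of every edge out of $x$, and $\Delta f(x)\leq0$ forces equality. Repeating this along a path from $x$ which leaves $W$, we find an edge leaving $W$ at whose head $f>0$. This is a contradiction.
\end{proof}

\begin{thebibliography}{BGS11}

\bibitem[AB51]{AB51} T. van Aardenne-Ehrenfest and N. G. de Bruijn, Circuits and trees in oriented linear graphs, \emph{Simon Stevin} 28 (1951), 203--217.

\bibitem[AFS25]{AFS25} A. Adriani, F. Fischer and A. G. Setti, Characterizations of $p$-parabolicity on graphs, arXiv preprint, July 2025.

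\bibitem[BGL07]{BGL07} I. Benjamini, O. Gurel-Gurevich and R. Lyons, Recurrence of random walk traces, \emph{Ann. Probab.} 35 (2007), 732--738.

\bibitem[BGS11]{BGS11} I. Benjamini, O. Gurel-Gurevich and O. Schramm, Cutpoints and resistance of random walk paths, \emph{Ann. Probab.} 39 (2011), 1122--1136.

\bibitem[Bla03]{B03} S. Blach\`ere, Cut times for random walks on the discrete Heisenberg group, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003), 621--638.

\bibitem[DF80]{DF80} P. Diaconis and D. Freedman, de Finetti's theorem for Markov chains, \emph{Ann. Probab.} 8 (1980), 115--130.

\bibitem[GO11]{GO11} S. Gr\"unew\"alder and K. Obermayer, The optimal unbiased value estimator and its relation to LSTD, TD and MC, \emph{Mach. Learn.} 83 (2011), 289--330.

\bibitem[HH23]{HH23} N. Halberstam and T. Hutchcroft, Most transient random walks have infinitely many cut times, \emph{Ann. Probab.} 51 (2023), 1932--1962.

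\bibitem[JLP08]{JLP08} N. James, R. Lyons and Y. Peres, A transient Markov chain with finitely many cutpoints, in \emph{Probability and Statistics: Essays in Honor of David A. Freedman}, IMS Collections 2 (2008), 24--29.

\bibitem[JP97]{JP97} N. James and Y. Peres, Cutpoints and exchangeable events for random walks, \emph{Theory Probab. Appl.} 41 (1997), 666--677.

\bibitem[Kai91]{K91} V. A. Kaimanovich, Poisson boundaries of random walks on discrete solvable groups, in \emph{Probability Measures on Groups X}, Plenum, 1991, 205--238.

\bibitem[LMS08]{LMS08} R. Lyons, B. J. Morris and O. Schramm, Ends in uniform spanning forests, \emph{Electron. J. Probab.} 13 (2008), 1702--1725.

\bibitem[LP16]{LP16} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem[MSZ78]{MSZ78} J.-F. Mertens, E. Samuel-Cahn and S. Zamir, Necessary and sufficient conditions for recurrence and transience of Markov chains, in terms of inequalities, \emph{J. Appl. Probab.} 15 (1978), 848--851.

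\bibitem[Val12]{V12} D. Valtorta, Reverse Khas'minskii condition, \emph{Math. Z.} 270 (2012), 165--177.

\bibitem[Whi55]{W55} P. Whittle, Some distribution and moment formulae for the Markov chain, \emph{J. Roy. Statist. Soc. Ser. B} 17 (1955), 235--242.

\bibitem[Wil96]{W96} D. B. Wilson, Generating random spanning trees more quickly than the cover time, in \emph{Proc. 28th ACM Symposium on Theory of Computing}, 1996, 296--303.

\bibitem[Zam84]{Z84} A. Zaman, Urn models for Markov exchangeability, \emph{Ann. Probab.} 12 (1984), 223--229.

\end{thebibliography}
\end{document}
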